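\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}

\begin{document}

\title[Uniform bounds for strong semistability]{Strong semistability on simply connected varieties and on general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
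\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $p>0$. Let $H$ be a very ample divisor on $X$, of degree $\delta=H^n$, and let $F$ be the absolute Frobenius morphism. For a torsion free sheaf $E$ of rank $r$ we put
$$\mu(E)=\frac{c_1(E)H^{n-1}}{r},\qquad \Delta(E)=\left(2rc_2(E)-(r-1)c_1(E)^2\right)H^{n-2}.$$
Stability always refers to $\mu$. The sheaf $E$ is \emph{strongly (semi)stable} if all the sheaves $F^{m*}E$ are (semi)stable. A Harder--Narasimhan filtration is \emph{strong} if its quotients are strongly semistable.

Mehta and Ramanathan [MR1] showed that semistable sheaves are strongly semistable when $\mu_{max}(\Omega_X)\leq 0$, for instance on homogeneous spaces. On an arbitrary variety the basic result is the following one ([L1, Theorem 2.7]).

\begin{thm}[Langer]\label{tL}
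For every torsion free sheaf $E$ there is an integer $m$ such that the Harder--Narasimhan filtration of $F^{m*}E$ is strong.
\end{thm}

This gives no control of $m$, so strong semistability remains an infinite list of conditions. On curves this cannot be helped. In characteristic $2$ there is a family of smooth plane quartics $C_t$, due to Monsky, such that $\Omega_{\bP^2}|_{C_t}$ is strongly semistable exactly when $t$ is transcendental over ${\mathbb F}_2$ (see [Mo], [BM]). In particular strong semistability is not an open condition.

The same difficulty appears in the restriction theorems for strong semistability of Langer [L2, Theorem 3.1] and Trivedi [T, Corollary 1.4]. Besides needing some positivity of the tangent bundle, they concern only \emph{very general} hypersurfaces, and over $\overline{\mathbb F}_p$ they do not produce a single hypersurface. One is led to ask:

{\it Is there a bound, independent of the sheaf, for the number of Frobenius pull backs that have to be tested? Does strong semistability survive restriction to a general hypersurface of large degree?}

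We show that the first answer is yes on every simply connected variety, that is, whenever the \'etale fundamental group is trivial. The bound involves neither the Chern classes nor the characteristic.

\begin{thm}\label{t1}
For all $n,\delta,r$ there is a constant $Q=Q(n,\delta,r)$ with the following property. Let $X$ be simply connected, of dimension $n$ and degree $\delta$, in any characteristic $p$. Let $E$ be a torsion free sheaf of rank $\leq r$ on $X$, and let $m\geq 0$ satisfy $p^{m+1}>Q$. Then
\begin{enumerate}
\item the Harder--Narasimhan filtration of $F^{m*}E$ is strong;
\item if $F^{m*}E$ is stable, then $E$ is strongly stable.
\end{enumerate}
In particular, if $p>Q$, every (semi)stable sheaf of rank $\leq r$ on $X$ is strongly (semi)stable.
\end{thm}

The theorem applies, for example, to all smooth complete intersections of dimension $\geq 2$ in projective space, however ample their canonical bundle. It also rules out Monsky's phenomenon. In the next statement the word ``strongly'' is to be ignored at points of characteristic $0$.

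\begin{cor}\label{c1}
Let $\sX\to S$ be a smooth projective polarized family of simply connected varieties of dimension $\geq2$ over a noetherian scheme, possibly of mixed characteristic. Let $\sE$ be a flat family of torsion free sheaves on its fibres. Then the set of $s\in S$ for which the geometric fibre $\sE_{\bar s}$ is strongly semistable is open. The same holds for strong stability.
\end{cor}

Behind Theorem~\ref{t1} is an effective result, valid for any fundamental group: instability which appears late is caused by a sheaf of discriminant zero. Fix an integer $c\geq 1$ such that $\sT_X(cH)$ is globally generated, and put
$$Q_0(\rho)=(4\rho^3c^2\delta^2)^{\rho}.$$

\begin{thm}\label{t2}
Let $X$ be arbitrary, let $E$ be torsion free of rank $r$, and let $\rho=2^r$.
\begin{enumerate}
\item Suppose that $F^{m*}E$ is semistable whenever $p^m\leq r^2\rho^2c\delta\, Q_0(\rho)$, but that $E$ is not strongly semistable. Then, for some $0<a<r$ and some $m$ with $p^m\leq Q_0(\rho)$, the sheaf $(\bigwedge^aF^{m*}E)^{**}$ has a saturated subsheaf $T$ of the same slope, with $\Delta(T)=0$, which is semistable but not strongly semistable.
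\item Suppose that $E$ is reflexive, $r\leq 3$ and $\Delta(E)\neq0$. If $F^{m*}E$ is stable whenever $p^m\leq Q_0(r)$, then $E$ is strongly stable.
\end{enumerate}
\end{thm}

The same method answers the second question in dimension at least three, with no hypothesis on the tangent bundle or on the fundamental group.

\begin{thm}\label{t3}
Let $n\geq 3$ and let $E$ be a strongly semistable torsion free sheaf on $X$. For every sufficiently large $d$ there is a nonempty Zariski open set $U\subset|dH|$ such that $E|_D$ is strongly semistable for all $D\in U$.
\end{thm}

Repeating this, one can restrict $E$ to a complete intersection surface over any algebraically closed field, including $\overline{\mathbb F}_p$.

The closest earlier results concern the reductions modulo $p$ of one fixed sheaf in characteristic $0$. Shepherd-Barron [SB, Theorem 5] proved that a semistable bundle of rank two is projectively flat if a dense set of its reductions is not strongly semistable. Langer [L4] recently extended this to stable sheaves which have rank $3$ or a stable symmetric square, using holonomy groups and ideas from [HP]. He deduced that almost all reductions of such a bundle on a simply connected variety are strongly stable. Corollary~\ref{c1} gives this for every stable sheaf. His examples also show that Theorem~\ref{t2}(2) does not extend to rank $4$. For sheaves with $\Delta=0$, Theorem~\ref{t3} follows from [L1, Theorem 5.2].

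Our proof takes the Pl\"ucker line of a destabilizing subsheaf and applies to it differential operators of growing order. The rank of the resulting subsheaves must stay constant over a long range of orders, a pigeonhole argument in the spirit of Faltings' product theorem [Fa]. At that point the subsheaf descends through all but boundedly many Frobenius morphisms. It is then so close to being numerically projectively flat that its discriminant, an integer, must vanish.

\begin{remark}
(1) Pulling back Monsky's bundles to $C_t\times\bP^1$ shows that simple connectedness cannot be dropped from Theorem~\ref{t1} or Corollary~\ref{c1}.

(2) Following Brenner [B], consider the surface $D\subset\bP^3$ given by $\sum x_i^{q+1}=0$, where $q=p^e>3$, and let $E=\Omega_{\bP^3}(1)$. The equation of $D$ defines a destabilizing subsheaf $\sO_D(-1)\subset F^{e*}E|_D$. So Theorem~\ref{t3} cannot hold for all smooth hypersurfaces. For $q=p$ large, $E|_D$ is stable by [L1, Theorem 5.2], so $Q$ has to depend on $\delta$.

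(3) The constant $Q$ is not effective, because Proposition~\ref{p1} is not. Theorem~\ref{t3} does not cover restriction from surfaces to curves, since our method needs a discriminant on $D$.
\end{remark}

\section{Sheaves with vanishing Chern classes}

We begin with a special case, which is treated by a compactness argument. For a fixed variety, a statement of this kind occurs in [ES, \S3].

\begin{proposition}\label{p1}
For all $n,\delta,R$ there is a constant $Q_1\geq1$ with the following property. Let $X$ be simply connected, of dimension $n$ and degree $\delta$, in any characteristic $p$. Let $W$ be a reflexive sheaf of rank $\leq R$ with $\det W\cong\sO_X$ and $\Delta(W)=0$. Let $l$ be the largest integer with $p^l\leq Q_1$. If $F^{l*}W$ is semistable, then it is trivial.
\end{proposition}

We use three known results.

\smallskip
\noindent{\bf Boundedness.} The variety $X$ spans a projective space of dimension $<n+\delta$. By [K, Corollary 6.11], all pairs $(X,H)$ with given $n,\delta$ are geometric fibres of one smooth projective family $\sX\to\sH$, with $\sH$ of finite type over $\mathbb Z$. In particular \emph{$c$ can be chosen to depend only on $n$ and $\delta$}. The semistable reflexive sheaves on these fibres which have rank $\leq R$, trivial determinant and $\Delta=0$ form a bounded family ([L1, Theorem 4.4], [L3, Theorem 2.1]). So they all occur in one flat family over an $\sH$-scheme $\sB$ of finite type.

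\smallskip
\noindent{\bf Theorem} ([EM, Theorem 1.1]). {\it Let $\sW_0,\sW_1,\ldots$ be coherent sheaves on a simply connected smooth projective variety in characteristic $p$, with $F^*\sW_{j+1}\cong\sW_j$ for all $j$. Then they are trivial bundles.}

\smallskip
\noindent The theorem is stated in [EM] for vector bundles, but such sheaves are automatically locally free by [dS, Lemma 6].

\smallskip
\noindent{\bf Theorem} ([S, Theorem 2], [MR2, Theorem 5.1]). {\it On a smooth complex projective variety, a semistable reflexive sheaf with $c_1=0$ and $c_2H^{n-2}=0$ is an iterated extension of unitary flat bundles.}

\smallskip
\noindent If the \'etale fundamental group is trivial, such a sheaf is trivial. Indeed the topological fundamental group then has no nontrivial linear representation, by Malcev's theorem, and consequently $H^1(\sO)=0$. By the Lefschetz principle the same holds over every algebraically closed field of characteristic $0$.

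\begin{proof}[Proof of Proposition~\ref{p1}]
Suppose that for each integer $i\geq1$ the value $Q_1=i$ admits a counterexample $(k_i,X_i,W_i,l_i)$. Fix a nonprincipal ultrafilter on the indices, to which ``almost all'' will refer. The ultraproduct $k_\infty$ of the fields $k_i$ is algebraically closed. A sequence of $k_i$-points of a scheme of finite type over $\mathbb Z$ defines a $k_\infty$-point, and every $k_\infty$-point arises in this way. That point lies in a given constructible subset if and only if almost all terms of the sequence do.

Choose points of $\sH$ representing the $X_i$. They define a smooth connected projective variety $X_\infty$ over $k_\infty$, and we claim that it is simply connected. A nontrivial connected finite \'etale cover of $X_\infty$ would extend to a finite \'etale cover of $\sX\times_{\sH}\operatorname{Spec}A$ with geometrically connected fibres, for some finitely generated subring $A\subset k_\infty$. The tautological $k_\infty$-point of $\operatorname{Spec}A$ would then give nontrivial connected \'etale covers of almost all $X_i$. This proves the claim.

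For $0\leq j\leq l_i$ the sheaf $F^{(l_i-j)*}W_i$ is semistable, so it is represented by a point of $\sB$. Taking $j=0$ we obtain a sheaf $\sW_0$ on $X_\infty$. It is reflexive and semistable, with trivial determinant and $\Delta=0$, because these conditions are constructible. If $k_\infty$ has characteristic $0$, it follows that $\sW_0$ is trivial.

If $k_\infty$ has characteristic $p$, then so have almost all $k_i$, and $l_i\to\infty$ along these indices. Hence for every $j\geq0$ the sheaves $F^{(l_i-j)*}W_i$ define a sheaf $\sW_j$ on $X_\infty$. Absolute Frobenius commutes with restriction to fibres, and the locus where two families of coherent sheaves have isomorphic geometric fibres is constructible. Therefore $F^*\sW_{j+1}\cong\sW_j$, and $\sW_0$ is trivial by [EM].

In both cases $F^{l_i*}W_i$ is trivial for almost all $i$, a contradiction.
\end{proof}

\section{The general case}

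For a vector bundle $A$ and a $\mathbb Q$-divisor class $\alpha$, we say that $A\langle\alpha\rangle$ is nef if $\sO(1)+\alpha$ is nef on the bundle $\bP(A)$ of rank one quotients. This property passes to quotients, extensions and pull backs. We call $A$ \emph{projectively flat} if $A\langle-c_1(A)/\rank A\rangle$ is nef, that is, if the pull back of $A$ to every smooth projective curve is semistable. Line bundles are projectively flat, and projectively flat bundles are strongly semistable.

For a torsion free sheaf $E$, let $L_{max}(E)$ and $L_{min}(E)$ be the values of $\mu_{max}(F^{m*}E)/p^m$ and $\mu_{min}(F^{m*}E)/p^m$ for $m\gg0$. They are well defined by Theorem~\ref{tL}. Put
$$I(E)=L_{max}(E)-L_{min}(E).$$
We shall need the following facts.

\begin{enumerate}
\item[(A)] Tensor products of strongly semistable sheaves are strongly semistable modulo torsion ([RR], [L1, Theorem 6.1]). Hence $I(\sEnd\,E)\leq 2I(E)$. Also $I((\bigwedge^aE)^{**})\leq aI(E)$, because outside codimension two $\bigwedge^aE$ is both a subbundle and a quotient of $E^{\otimes a}$.
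\item[(B)] There is a constant $C_\rho$, depending only on $\rho,p,c,\delta$, such that every torsion free sheaf $G$ of rank $\rho$ satisfies
$$\delta\Delta(G)+\rho^2(\mu_{max}(G)-\mu(G))(\mu(G)-\mu_{min}(G))+C_\rho\geq0$$
([L1, Theorem 5.1]).
\item[(C)] A strongly semistable reflexive sheaf $G$ has $\Delta(G)\geq0$ ([L1, Theorem 3.2]). If $\Delta(G)=0$, it is a projectively flat vector bundle ([FuL, Theorem C]; see also [L3, \S\S4, 5]).
\item[(D)] A nef vector bundle on a smooth projective surface satisfies $0\leq c_2\leq c_1^2$ ([FL]).
\end{enumerate}

The first lemma is a standard use of the Cartier connection (compare [L1, \S2]). We use repeatedly that two distinct slopes of sheaves of rank $\leq r$ differ by at least $1/r^2$.

\begin{lemma}\label{l1}
Let $E$ be torsion free of rank $\leq r$, and let $m\geq0$.
\begin{enumerate}
\item If $p^mI(E)<1/r^2$, then $F^{m*}E$ is semistable.
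\item If $p^{m+1}I(E)\geq rc\delta$, then $F^{m*}E$ has a proper nonzero saturated subsheaf $E'$ with $L_{min}(E')>L_{max}(F^{m*}E/E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\mu_{max}(F^{m*}E)-\mu_{min}(F^{m*}E)\leq p^mI(E)$.

For (2), choose $l\geq m$ such that the Harder--Narasimhan filtration of $F^{l*}E$ is strong. Let $E'$ be the step at which the slope drops most. Then
\begin{equation}\label{e1}
L_{min}(E')-L_{max}(F^{l*}E/E')>p^lI(E)/r.
\end{equation}
If $l>m$, the right side is at least $c\delta$, so there is no nonzero map $E'(-cH)\to F^{l*}E/E'$. As $\sT_X(cH)$ is globally generated, the map $\sT_X\otimes E'\to F^{l*}E/E'$ induced by the Cartier connection vanishes. So $E'$ is the pull back of a saturated subsheaf of $F^{(l-1)*}E$, which satisfies (\ref{e1}) with $l-1$ in place of $l$. We continue until $l=m$.
\end{proof}

The next lemma will be applied both to $X$ and to the generic hypersurface in $X$, so we work in the following setting. Let $k'$ be a finitely generated extension of $k$. Let $Y$ be a smooth projective geometrically connected variety over $k'$, with a very ample divisor $H$ of degree $\delta_Y$. Slopes and nefness are computed over the algebraic closure of $k'$. The scheme $Y$ is a localization of a smooth $k$-variety, so the sheaf $\sT_{Y/k}$ of $k$-linear derivations is a vector bundle. We assume:
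\begin{equation}\label{e2}
\begin{gathered}
\text{$\sT_{Y/k}(cH)$ has a filtration by subbundles}\\
\text{with globally generated quotients.}
\end{gathered}
\end{equation}

Let $\sD_t$ be the sheaf of all $k$-linear differential operators of order $\leq t$ on $\sO_Y$. The quotient $\sD_i/\sD_{i-1}$ is the $i$-th divided power of $\sT_{Y/k}$. For a vector bundle $A$ we form $\sD_t\otimes A$ using the right $\sO_Y$-module structure of $\sD_t$, and regard it as a vector bundle through the left one. By (\ref{e2}),
\begin{equation}\label{e3}
\begin{gathered}
\text{$\sD_t\otimes A$ has a filtration by subbundles with quotients $B\otimes A$,}\\
\text{where each $B(ctH)$ is globally generated.}
\end{gathered}
\end{equation}
In particular, if $A$ is projectively flat, then
\begin{equation}\label{e4}
(\sD_t\otimes A)\langle-\alpha\rangle\ \text{ is nef, where }\ \alpha=\frac{c_1(A)}{\rank A}-ctH.
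\end{equation}

An operator $P$ of order $<p^M$ commutes with $p^M$-th powers. Hence it acts on any sheaf of the form $F^{M*}V$ by $P(f\otimes v)=P(f)\otimes v$. Given a map $\phi:A\to F^{M*}V$ and $t<p^M$, let $J_t$ be the image of the $\sO_Y$-linear map
$$\sD_t\otimes A\longrightarrow F^{M*}V,\qquad P\otimes a\longmapsto P(\phi(a)).$$
Then $\phi(A)=J_0\subset J_1\subset\cdots$, and $\sD_sJ_t\subset J_{s+t}$ for $s+t<p^M$.

\begin{lemma}\label{l2}
Let $V$ be a reflexive sheaf of rank $\leq\rho$ on $Y$. Let $\phi:A\to F^{M*}V$ be a nonzero map from a projectively flat bundle with $\mu(A)\geq\mu(F^{M*}V)$. Let $b\geq3$ be an integer with $b^\rho<p^M$. Then there are integers $m\geq0$, $t\geq1$ and a saturated subsheaf $T\subset F^{m*}V$ such that, with $q=p^{M-m}$,
\begin{enumerate}
\item $p^m\leq b^\rho$ and $t<q/(b-1)$;
\item $J_t$ is a subsheaf of full rank of $F^{(M-m)*}T$;
\item $\mu(T)>\mu(F^{m*}V)-c\delta_Y/(b-1)$.
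\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=\lfloor(p^M-1)/b^\rho\rfloor\geq1$, so that $b^\rho t_0<p^M\leq2b^\rho t_0$. The $\rho+1$ sheaves
$$J_{t_0}\subset J_{bt_0}\subset\cdots\subset J_{b^\rho t_0}$$
have ranks between $1$ and $\rho$. So $\rank J_t=\rank J_{bt}$ for some $t=b^it_0$ with $0\leq i<\rho$. The generic fibre of $J_t$ is then stable under all operators of order $\leq(b-1)t$.

Let $q$ be the smallest power of $p$ which exceeds $(b-1)t$. Then $q=p^{M-m}$ with $m\geq0$, and
$$p^m=\frac{p^M}{q}<\frac{2b^\rho t_0}{(b-1)t_0}\leq b^\rho.$$
This gives (1).

Let $K$ be the function field of $Y$, and choose a separating transcendence basis $(x_i)$ of $K/k$. The ring $\operatorname{End}_{K^q}(K)$ is generated by $K$ and the divided derivatives $\partial_{x_i}^{[p^e]}$ with $p^e<q$. These have order at most $q/p\leq(b-1)t$. So the generic fibre of $J_t$ is stable under the matrix algebra $\operatorname{End}_{K^q}(K)$.

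The generic fibre of $F^{M*}V$ is $K\otimes_{K^q}N$, where $N$ is the generic fibre of $F^{m*}V$, viewed as a vector space over $K^q\cong K$. The matrix algebra acts on the first factor, so every submodule has the form $K\otimes_{K^q}N'$ for a subspace $N'\subset N$. Take the $N'$ which corresponds to $J_t$, and let $T\subset F^{m*}V$ be the saturated subsheaf with generic fibre $N'$. Since $F$ is flat, $F^{(M-m)*}T$ is saturated in $F^{M*}V$, and (2) follows.

Finally, restricting (\ref{e4}) to a general complete intersection curve gives $\mu(J_t)\geq\mu(A)-ct\delta_Y$. Thus
$$q\mu(T)\geq\mu(J_t)\geq q\mu(F^{m*}V)-ct\delta_Y,$$
which implies (3).
\end{proof}

We now return to $X$ and prove the main lemma.

\begin{lemma}\label{l3}
Let $V$ be a reflexive sheaf of rank $\leq\rho$ on $X$ such that $F^{m*}V$ is semistable whenever $p^m\leq Q_0(\rho)$. Let $p^M>Q_0(\rho)$, and let $A\subset F^{M*}V$ be an invertible subsheaf with $\mu(A)\geq\mu(F^{M*}V)$. Then there are an $m$ with $p^m\leq Q_0(\rho)$ and a saturated subsheaf $T\subset F^{m*}V$ such that
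$$A\subset F^{(M-m)*}T,\qquad\mu(T)=\mu(F^{m*}V),\qquad\Delta(T)=0.$$
\end{lemma}

The condition on $M$ is harmless, since we can always pull $A$ back further.

\begin{proof}
Apply Lemma~\ref{l2} with $Y=X$ and $b=4\rho^3c^2\delta^2$. We have $c\delta/(b-1)<1/\rho^2$ and $F^{m*}V$ is semistable, so $\mu(T)=\mu(F^{m*}V)$. It remains to compute $\Delta(T)$. Put
$$G=F^{(M-m)*}T,\qquad \tau=\rank T,\qquad\ell=\rho c\delta t,\qquad t'=t+\ell.$$
Then $\mu(G)\leq\mu(A)$. Since $t'\leq2\rho c\delta t$ and $b-1\geq3\rho^3c^2\delta^2$, we have
\begin{equation}\label{e5}
t'<\frac{2q}{3\rho^2c\delta}<q.
\end{equation}
Let $X^\circ$ be the open set where $T$ is locally free. Its complement has codimension $\geq3$, because $T$ is reflexive.

\smallskip
\noindent{\it Claim.} $J_{t'}=G$ on $X^\circ$.

\smallskip
The generically surjective map $\sD_t\otimes A\to G$ induces a nonzero map
$${\textstyle\bigwedge^\tau}\left((\sD_t\otimes A)\otimes A^{-1}(ctH)\right)\longrightarrow\det\left(G\otimes A^{-1}(ctH)\right).$$
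By (\ref{e3}) the source has a filtration with globally generated quotients. On the first step of the filtration on which the map is nonzero, it factors through such a quotient. So the image contains a nonzero global section. The target is a line bundle of degree $\leq\tau ct\delta\leq\ell$. As $H$ is very ample, this section vanishes to order at most $\ell$ at every closed point.

Let $x\in X^\circ$ be a closed point. Choose a frame of $G$ near $x$ which is pulled back from a frame of $T$. Operators of order $<q$ preserve $G$ and act coordinatewise in this frame. By the previous paragraph there are germs $s_1,\ldots,s_\tau$ of $J_t$ at $x$ whose matrix of coordinates $(f_{ij})$ satisfies $\det(f_{ij})\notin{\mathfrak m}_x^{\ell+1}$.

Let $\lambda\in k^\tau$ be nonzero. Then $\sum_j\lambda_jf_{ij}\notin{\mathfrak m}_x^{\ell+1}$ for some $i$, as one sees by a column operation. Hence there is an operator $P$ of order $\leq\ell$ with $\sum_j\lambda_jP(f_{ij})(x)\neq0$. Since $Ps_i$ lies in $J_{t'}$, no nonzero linear form on the fibre $G(x)$ vanishes on the image of $J_{t'}$. The claim follows from Nakayama's lemma.

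\smallskip
Let $S\subset X^\circ$ be a smooth surface cut out by $n-2$ general members of $|H|$. By the claim and (\ref{e4}), the vector bundle $N=(G\otimes A^{-1}(ct'H))|_S$ is nef. By (\ref{e5}),
$$0\leq c_1(N)\cdot H\leq\rho c\delta t'<\frac{2q}{3\rho}.$$
The Hodge index theorem gives $c_1(N)^2<4q^2/(9\rho^2)$. Now (D) yields
$$q^2|\Delta(T)|=|\Delta(N)|\leq(\tau+1)c_1(N)^2<q^2.$$
Since $\Delta(T)$ is an integer, it is zero.
\end{proof}

Combining this with Section 2, we find that $I(E)$ cannot be small and positive on a simply connected variety.

\begin{cor}\label{c2}
For all $n,\delta,r$ there are constants $0<\epsilon<1$ and $Q_2$ with the following property. Let $X$ be simply connected, of dimension $n$ and degree $\delta$. Let $E$ be torsion free of rank $\leq r$, with $I(E)<\epsilon$. Then $E$ is strongly semistable. If moreover $F^{m*}E$ is stable whenever $p^m\leq Q_2$, then $E$ is strongly stable.
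\end{cor}

\begin{proof}
Choose $c$ depending only on $n$ and $\delta$. Put $\rho=2^r$ and $Q_0=Q_0(\rho)$, and let $Q_1$ be the constant of Proposition~\ref{p1} for $R=\rho^2$. We take
$$Q_2=Q_0Q_1,\qquad\epsilon=\frac1{2r\rho^5Q_2}.$$
Let $p^M>Q_2$, and let $E'\subset F^{M*}E$ be a saturated subsheaf of rank $a$, with $0<a<\rank E$ and $\mu(E')\geq\mu(F^{M*}E)$. It is enough to show that equality holds, and that $E'$ is pulled back from some $F^{j*}E$ with $p^j\leq Q_2$.

Put $V=(\bigwedge^aE)^{**}$ and $A=\det E'\subset F^{M*}V$. By (A) we have $I(V)<1/(2\rho^5Q_2)$. By Lemma~\ref{l1}(1), the hypotheses of Lemma~\ref{l3} hold. Let $T\subset F^{m*}V$ be the subsheaf which that lemma provides, and let $\tau$ be its rank. Since $\mu(T)=\mu(F^{m*}V)$,
$$I(T)\leq\tau\left(L_{max}(T)-\mu(T)\right)\leq\rho\,p^mI(V)<\frac1{2\rho^4Q_1}.$$
The reflexive sheaf $W=\sEnd\,T$ has rank $\leq R$, trivial determinant, $\Delta(W)=2\tau^2\Delta(T)=0$ and $I(W)<1/(R^2Q_1)$. By Lemma~\ref{l1}(1) and Proposition~\ref{p1}, the sheaf $\sEnd(F^{l*}T)$ is trivial for some $l$ with $p^l\leq Q_1$.

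The $k$-algebra $\operatorname{End}(F^{l*}T)$ therefore becomes a matrix algebra over the function field of $X$. So it is itself a matrix algebra of size $\tau$. It follows that $F^{l*}T\cong L^{\oplus\tau}$, where $L$ is reflexive of rank one, hence invertible.

Put $j=m+l$, so that $p^j\leq Q_2$, and put $L'=F^{(M-j)*}L$. We have $A\subset L'^{\oplus\tau}$ and $\mu(A)\geq\mu(F^{M*}V)=\mu(L')$. Hence each nonzero component $A\to L'$ is an isomorphism, and any two of them differ by a constant. Thus $\mu(E')=\mu(F^{M*}E)$, and $A$ is the pull back of a subsheaf of $F^{j*}V$. A subspace is defined over a subfield as soon as its Pl\"ucker line is. So $E'$ is the pull back of a saturated subsheaf of $F^{j*}E$.
\end{proof}

The remaining lemmas are needed only for Theorem~\ref{t3}. The next one is extracted from Bogomolov's proof of his restriction theorem, in the form given in [L1, Theorem 5.2]. Slopes on a hypersurface are taken with respect to the restriction of $H$.

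\begin{lemma}\label{l4}
Let $G$ be a stable reflexive sheaf of rank $\rho\geq2$ on $X$, and let $d$ be sufficiently large. Let $D\in|dH|$ be smooth, defined over any algebraically closed extension of $k$. Then every subsheaf $T\subset G|_D$ of rank $0<\tau<\rho$ satisfies
$$\mu(T)\leq\mu(G|_D)-\frac{d}{4\rho^2}.$$
\end{lemma}

\begin{proof}
Put $\sigma=\rho-\tau$ and $e=\mu(G|_D)-\mu(T)$. Let $G'\subset G$ be the inverse image of $T$. A Chern class computation gives
$$\mu(G')=\mu(G)-\frac{\sigma d\delta}{\rho},\qquad\Delta(G')=\Delta(G)-\sigma\tau d^2\delta+2\rho\tau e.$$
Since $G(-D)\subset G'\subset G$ and $G$ is stable, we have $\mu_{max}(G')\leq\mu(G)-1/\rho^2$ and $\mu_{min}(G')\geq\mu(G)-d\delta$. So (B) gives
\begin{align*}
0&\leq\delta\Delta(G')+\rho^2\left(\frac{\sigma d\delta}{\rho}-\frac1{\rho^2}\right)\frac{\tau d\delta}{\rho}+C_\rho\\
&=2\delta\rho\tau\left(e-\frac d{2\rho^2}\right)+\delta\Delta(G)+C_\rho.
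\end{align*}
The last two terms do not depend on $d$, and the lemma follows.
\end{proof}

On a hypersurface of degree $d$ the constant $Q_0$ of Lemma~\ref{l3} grows with $d$. The following inequality replaces the last part of that lemma by an estimate which does not.

\begin{lemma}\label{l5}
Let $G$ be a vector bundle of rank $\rho\geq2$ with $\Delta(G)>0$ on a smooth polarized surface $(S,H)$. Suppose that $G\langle\beta H-c_1(G)/\rho\rangle$ is nef, where $\beta>0$. Let $\sG\to G$ be a generically surjective map from a vector bundle such that $\sG\langle-\alpha\rangle$ is nef. Then
$$\Delta(G)\leq8\rho^2\beta\,(c_1(G)-\rho\alpha)\cdot H.$$
\end{lemma}

\begin{proof}
Put $\gamma=c_1(G)-\rho\alpha$. On $\bP(G)$, which has dimension $\rho+1$, let $\zeta=c_1(\sO(1))$ and $z=\zeta-c_1(G)/\rho$. Then $z^{\rho+1}=-\Delta(G)/(2\rho)$, and $z^\rho$ has intersection zero with every divisor pulled back from $S$. Consider the nef class $w=z+2\beta H$, and put
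$$v=\binom{\rho+1}2(2\beta)^2H^2,\qquad x=w^{\rho+1}=v-\frac{\Delta(G)}{2\rho}.$$
The inequality $(z+\beta H)^{\rho+1}\geq0$ shows that $3v/4\leq x<v$.

The image of $\sG$ in $\sO_{\bP(G)}(1)$ defines an ideal sheaf, which is trivial over a dense open subset of $S$. Blow it up, and let $\Gamma$ be the effective Cartier divisor which it defines on the blow up. The line bundle $\sO(\zeta-\Gamma)$ is a quotient of the pull back of $\sG$. So $\zeta-\Gamma-\alpha$ is nef, and on a general fibre over $S$ it is the hyperplane class. Hence
$$u=(\zeta-\Gamma-\alpha)+2\beta H=w+\gamma/\rho-\Gamma$$
is nef, and the binomial expansion gives $u^{\rho+1}\geq v$. Since $\Gamma\cdot w^\rho\geq0$, we also have $u\cdot w^\rho\leq x+2\beta\,\gamma\cdot H$.

The Khovanskii--Teissier inequality for nef classes ([Laz, Theorem 1.6.1 and Remark 1.6.5]) says that $(u\cdot w^\rho)^{\rho+1}\geq u^{\rho+1}(w^{\rho+1})^\rho$. Therefore
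\begin{align*}
2\beta\,\gamma\cdot H&\geq x\left((v/x)^{1/(\rho+1)}-1\right)\geq\frac{x\log(v/x)}{\rho+1}\\
&\geq\frac{x(v-x)}{(\rho+1)v}\geq\frac{3\Delta(G)}{8\rho(\rho+1)}.
\end{align*}
As $\rho+1\leq3\rho/2$, this proves the lemma.
\end{proof}

Let $\eta$ be the generic point of $|dH|$, and let $D_{\bar\eta}$ be the geometric generic hypersurface. As in [Fl] and [L2], we now differentiate along the parameters of the hypersurface as well.

\begin{lemma}\label{l6}
Let $n\geq3$, and let $V$ be a strongly stable reflexive sheaf on $X$ with $\Delta(V)>0$. Let $d$ be sufficiently large. Then, for all $M\geq0$, there is no nonzero map $A\to F^{M*}V|_{D_{\bar\eta}}$ from a projectively flat bundle $A$ with $\mu(A)\geq\mu(F^{M*}V|_{D_{\bar\eta}})$.
\end{lemma}

\begin{proof}
Let $\rho\geq2$ be the rank of $V$. Choose positive integers $\beta_1,\beta_2$ such that $V(\beta_1H)$ is globally generated and $\beta_2H-c_1(V)/\rho$ is nef. Put
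$$\beta=\beta_1+\beta_2,\qquad b=8\rho^3\beta c\delta+2.$$
Embed $X$ in $\bP^N$ by $H$. Take $d$ so large that $H^0(\sO_{\bP^N}(d))\to H^0(\sO_X(dH))$ is onto, and that Lemma~\ref{l4} applies to the finitely many sheaves $F^{m*}V$ with $p^m\leq b^\rho$.

Suppose that a map as in the statement exists. It is defined over a finite extension of $k(\eta)$. After pulling it back by a power of Frobenius, we may assume that $p^M>b^\rho$, and that $A$ and the map are defined over a finite \emph{separable} extension $k'$ of $k(\eta)$. Let $Y$ be the generic hypersurface over $k'$.

We check that (\ref{e2}) holds for $Y$, with the same $c$ as for $X$. Let $Z\subset X\times|dH|$ be the incidence variety. Since $k'/k(\eta)$ is separable, $\sT_{Y/k}$ is the pull back of $\sT_Z$. It is thus an extension of $\sT_X|_Y$ by $\sT_{Z/X}|_Y$. Now $Z$ is the bundle of lines in the kernel of the evaluation map $H^0(\sO_X(dH))\otimes\sO_X\to\sO_X(dH)$. This kernel is a quotient of the restriction to $X$ of the syzygy bundle
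$$\sV_d=\ker\left(H^0(\sO_{\bP^N}(d))\otimes\sO_{\bP^N}\to\sO_{\bP^N}(d)\right).$$
The line bundle $\sO_{|dH|}(1)$ is trivial on $Y$. So the relative Euler sequence shows that $\sT_{Z/X}|_Y$ is a quotient of $\sV_d|_Y$. Finally $\sV_d(1)$ is globally generated, because the syzygies among the monomials of degree $d$ are generated by linear ones. This proves (\ref{e2}).

Apply Lemma~\ref{l2} to $V|_Y$. Here $\delta_Y=d\delta$, so the subsheaf $T\subset F^{m*}V|_Y$ satisfies
$$\mu(T)>\mu(F^{m*}V|_Y)-\frac{cd\delta}{b-1}>\mu(F^{m*}V|_Y)-\frac d{4\rho^2}.$$
By Lemma~\ref{l4}, $T$ has rank $\rho$. Hence $\sD_t\otimes A\to F^{M*}V|_Y$ is generically surjective, with $t<p^M/(b-1)$.

Let $S\subset D_{\bar\eta}$ be a smooth surface cut out by $n-3$ general members of $|H|$. Then $V$ is locally free along $S$, and the above map stays generically surjective on $S$. We apply Lemma~\ref{l5} to $G=F^{M*}V|_S$ and $\sG=(\sD_t\otimes A)|_S$, with $\alpha$ as in (\ref{e4}) and with $p^M\beta$ in place of $\beta$. The assumption on $\mu(A)$ gives $(c_1(G)-\rho\alpha)\cdot H\leq\rho ctd\delta$. We obtain
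$$p^{2M}d\,\Delta(V)=\Delta(G)\leq8\rho^3p^M\beta ctd\delta<p^{2M}d.$$
This is impossible, since $\Delta(V)$ is a positive integer.
\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $c$, $\epsilon$ and $Q_2$ be as in Corollary~\ref{c2} and its proof, and put $\Lambda=rc\delta/\epsilon>1$. These constants depend only on $n,\delta,r$. Let $m(E)$ be the least $m$ for which the Harder--Narasimhan filtration of $F^{m*}E$ is strong. We show by induction on $\rank E\leq r$ that
$$p^{m(E)}\leq\Lambda^{\rank E-1}.$$
If $I(E)=0$, then $m(E)=0$. Otherwise $I(E)\geq\epsilon$ by Corollary~\ref{c2}. Let $j$ be the largest integer with $p^j\leq\Lambda$. Then $p^{j+1}I(E)>rc\delta$, so Lemma~\ref{l1}(2) gives an exact sequence of nonzero torsion free sheaves
$$0\longrightarrow E'\longrightarrow F^{j*}E\longrightarrow E''\longrightarrow0,\qquad L_{min}(E')>L_{max}(E'').$$
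For every $l\geq0$, the Harder--Narasimhan filtration of $F^{(j+l)*}E$ is obtained by joining those of $F^{l*}E'$ and $F^{l*}E''$. Hence $m(E)\leq j+\max\{m(E'),m(E'')\}$, which completes the induction.

Put $Q=\max\{\Lambda^{r-1},Q_2\}$, and let $p^{m+1}>Q$. Then $m\geq m(E)$, which proves (1). Suppose that $F^{m*}E$ is stable. Then $I(E)=0$ by (1). Also $F^{j*}E$ is stable for all $j\leq m$, and in particular whenever $p^j\leq Q_2$. So (2) follows from Corollary~\ref{c2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
We may assume that $S$ is connected and that the polarization is relatively very ample. Then $n$, $\delta$ and the rank $r$ are constant. Let $Q=Q(n,\delta,r)$.

Slope semistability of geometric fibres is an open condition in flat families (see [HL, Proposition 2.3.1] and its proof). So the locus $Z_0\subset S$ where $\sE_{\bar s}$ is not semistable is closed. For each prime $p\leq Q$ choose $m$ with $p^{m+1}>Q$. Over the closed subscheme $S\otimes{\mathbb F}_p$ the sheaf $F^{m*}\sE$ is again a flat family, because the relative Frobenius of a smooth morphism is flat. So the locus $Z_p\subset S\otimes{\mathbb F}_p$ where $F^{m*}\sE_{\bar s}$ is not semistable is closed.

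By Theorem~\ref{t1}, the locus where $\sE_{\bar s}$ is not strongly semistable is the finite union $Z_0\cup\bigcup_{p\leq Q}Z_p$. The argument for stability is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
(1) Write $Q_0=Q_0(\rho)$. Apply Lemma~\ref{l1}(2) to the largest $m$ with $p^m\leq r^2\rho^2c\delta Q_0$. Since $F^{m*}E$ is semistable, we get $I(E)<1/(r\rho^2Q_0)$.

Choose $M$ with $p^M>Q_0$ such that $F^{M*}E$ has a saturated subsheaf $E'$ with $\mu(E')>\mu(F^{M*}E)$. Let $a=\rank E'$ and $V=(\bigwedge^aE)^{**}$. By (A) and Lemma~\ref{l1}(1), $F^{m*}V$ is semistable whenever $p^m\leq Q_0$. Lemma~\ref{l3}, applied to $A=\det E'$, gives a saturated subsheaf $T\subset F^{m*}V$ of the same slope with $\Delta(T)=0$. It is semistable because $F^{m*}V$ is. It is not strongly semistable because $A$ destabilizes $F^{(M-m)*}T$.

(2) Suppose that $F^{M*}E$ is not stable, where $p^M>Q_0(r)$. Since $r\leq3$, for $V=E$ or for $V=E^*$ there is an invertible subsheaf $A\subset F^{M*}V$ with $\mu(A)\geq\mu(F^{M*}V)$. The subsheaf $T$ of Lemma~\ref{l3} must be all of $F^{m*}V$, because that sheaf is stable. Hence $\Delta(E)=\Delta(V)=0$, a contradiction.
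\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
We may replace $E$ by $E^{**}$ and assume that its rank $r$ is at least $2$. By (A) the sheaves $(\bigwedge^aE)^{**}$ are strongly semistable. The length of a Jordan--H\"older filtration does not decrease under Frobenius pull back, and it is bounded by the rank. So there is an $e$ such that each $F^{e*}(\bigwedge^aE)^{**}$, $0<a<r$, has a filtration whose quotients are torsion free, strongly stable and of the same slope. Let $V_1,\ldots,V_s$ be the reflexive hulls of all these quotients.

Call a hypersurface $D$ \emph{admissible} if it is smooth, all $V_i|_D$ are reflexive, and $D$ meets in codimension $\geq2$ the locus where $E$ or one of the quotients is not locally free. A general hypersurface is admissible by [HL, Corollary 1.1.14], and so is the geometric generic one.

Suppose that $D$ is admissible and that $E|_D$ is not strongly semistable. The determinant of a destabilizing subsheaf of a high Frobenius pull back maps nontrivially to one of the quotients above, at first outside codimension two. By reflexivity we get, for some $i$ and some $M$,
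\begin{equation}\label{e6}
\text{an invertible subsheaf }A\subset F^{M*}V_i|_D\ \text{ with }\ \mu(A)>\mu(F^{M*}V_i|_D).
\end{equation}
Here necessarily $\Delta(V_i)>0$. Otherwise $V_i$ would be projectively flat by (C), and $V_i|_D$ would be strongly semistable.

Fix any $d$ so large that Lemma~\ref{l6} applies to all $V_i$ with $\Delta(V_i)>0$. Then (\ref{e6}) is impossible on $D_{\bar\eta}$, so $E|_{D_{\bar\eta}}$ is strongly semistable. By (A), so are its reflexive exterior powers. Hence so is each $V_i|_{D_{\bar\eta}}$, since outside codimension two it is a graded piece of a filtration of a strongly semistable sheaf by subsheaves of the same slope.

It remains to pass from the generic hypersurface to a general one. The smooth members $D$ of $|dH|$ have dimension $n-1\geq2$ and degree $d\delta$. There is one integer $c'$ such that $\sT_D(c'H)$ is globally generated for all of them. So Lemma~\ref{l3}, with $\rho=2^r$, holds on all of them with one constant $Q_0'$. We claim that there is a nonempty open set $U\subset|dH|$ of admissible hypersurfaces such that, for $D\in U$, for all $i$ with $\Delta(V_i)>0$ and for all $m$ with $p^m\leq Q_0'$,
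\begin{enumerate}
\item[(i)] $F^{m*}V_i|_D$ is semistable;
\item[(ii)] $F^{m*}V_i|_D$ has no nonzero saturated subsheaf $T$ of the same slope with $\Delta(T)=0$.
\end{enumerate}

There are only finitely many pairs $(i,m)$, so we may treat them one at a time. We work over an open set on which the sheaves $F^{m*}V_i|_D$ form a flat family. Condition (i) is open and holds at $\eta$.

For (ii), the torsion free quotients of the sheaves $F^{m*}V_i|_D$ which have the same slope form a bounded family, by Grothendieck's lemma [HL, Lemma 1.7.9]. They are therefore parametrized by a subscheme of finite type of the relative Quot scheme, on which the discriminant of the kernel is locally constant. So the locus where (ii) fails is constructible. It does not contain $\eta$. Indeed, such a subsheaf $T$ on $D_{\bar\eta}$ would be reflexive and strongly semistable, hence projectively flat by (C), contrary to Lemma~\ref{l6}. This proves the claim.

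Let $D\in U$, and suppose that $E|_D$ is not strongly semistable. Then we have (\ref{e6}), and we may assume that $p^M>Q_0'$. By (i), Lemma~\ref{l3} applies on $D$. It produces a subsheaf which is excluded by (ii). Hence $E|_D$ is strongly semistable for every $D\in U$.
\end{proof}

\end{document}
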